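\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{{\cal O}}
\newcommand{\cM}{{\cal M}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\head}[1]{\vspace{0.4cm}\noindent{\bf #1}\par\nopagebreak\vspace{0.2cm}}

\title{The recognition of locally finite and of locally nilpotent
polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D_1,\ldots,D_r$ be vector fields in $n$ variables whose coefficients
are polynomials of degree at most $d$ over a field of characteristic zero.
Suppose that the coordinates belong to a finite dimensional space of
polynomials preserved by all the $D_i$. We prove that the dimension of the
smallest such space is bounded by a computable function of $n$ and $d$
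alone. The same holds on every affine variety defined in degree at most $d$.
This solves the recognition problem in all dimensions: one can decide
whether a derivation is locally nilpotent, whether it is locally finite, and
whether finitely many derivations generate a locally finite Lie algebra.
All these conditions are Zariski closed. A similar bound is obtained for
unipotent automorphisms.
\end{abstract}

\section{Introduction}

A linear operator acting on polynomials is called locally finite, or exactly
solvable, when every polynomial belongs to a finite dimensional invariant
space. It is called locally nilpotent when every polynomial is annihilated
by one of its powers. For vector fields both notions are geometric. The
locally nilpotent fields are the generators of the algebraic actions of the
additive group \cite{essen2,freud}. The locally finite ones are those whose
flow is polynomial in the initial conditions \cite{bm,cz}.It is easy to certify that a field $D$ is locally nilpotent: one applies it
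to the coordinates until zero comes out. If zero does not come out, one
needs to know when to stop. The recognition problem asks for an algorithm
which decides whether a given $D$ is locally nilpotent, or locally finite.
It goes back to the question of Meisters on polynomial flows \cite{meisters}
and is discussed in the monographs \cite{essen2,freud}.

In two variables the situation is well understood. The locally nilpotent
fields were classified by Rentschler \cite{rent} and the polynomial flows by
Bass and Meisters \cite{bm}. Van den Essen \cite{essen1} then solved the
recognition problem in the plane. In three or more variables no comparable
classification is available. Particular fields, such as the one of the
Lorenz equations, have been shown not to be locally finite
\cite{coomes,essen1}, but as far as we know neither a general algorithm nor
a bound on the order of nilpotency has been found. A related question is
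whether the locally nilpotent, or locally finite, fields of an affine
variety form a closed set. Furter and Kraft \cite{fk} obtained a weak form
of closedness.

In this paper we answer these questions for any number of variables, for any
affine variety and for any finite family of fields. The notations and three
examples are given in Sect.~2. The bounds are stated in Sect.~3, together
with their consequences. In Sect.~4 we show that the leading exponent of a
formal solution of an algebraic differential system belongs to a computable
finite set, provided that the linearized system can be solved without
logarithms. This result is applied in Sect.~5 to the universal family of
vector fields, the coefficients being treated as additional unknown
functions. Sect.~6 deals with automorphisms.

\section{Vector fields preserving finite dimensional spaces}

Let $k$ be a field of characteristic zero and let $n,d\geq1$. We consider a
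reduced algebra
\be
k[X]=k[x_1,\ldots,x_n]/(e_1,\ldots,e_s)\ ,\qquad \deg e_l\leq d\ ,
\label{alg}
\ee
and $k$-derivations $D_1,\ldots,D_r$ of $k[X]$ given by
\be
D_i=\sum_{j=1}^n p_{ij}\,\frac{\partial}{\partial x_j}\ ,\qquad
\deg p_{ij}\leq d\ .
\label{fields}
\ee
The main case is the affine space, where all the $e_l$ vanish. For a word
$w=i_1\ldots i_l$ of length $|w|=l$ we write $D_w=D_{i_1}\cdots D_{i_l}$.
We put
\be
V_l={\rm span}\,\{D_wx_j\ :\ |w|\leq l,\ 1\leq j\leq n\}\ ,\qquad
V=\bigcup_{l\geq 0}V_l\ .
\ee
Thus $V$ is the smallest invariant space containing the coordinates. The
family (\ref{fields}) is {\it locally finite} if every element of $k[X]$
lies in a finite dimensional space preserved by all the $D_i$. By the
Leibniz rule this is equivalent to $\dim V<\infty$.

The following examples, each with a single field, show what can be expected.
\begin{itemize}
\item The triangular field
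$D=\partial_1+x_1^d\partial_2+\cdots+x_{n-1}^d\partial_n$ is locally
nilpotent, and $D^Nx_n\neq0$ for $N=1+d+\cdots+d^{n-1}$. A bound on $\dim V$
must therefore grow at least like $d^{n-1}$.
\item For a positive integer $N$ consider the quadratic field
\be
D=Nxy\,\partial_x-y^2\partial_y\ ,\qquad D(xy^j)=(N-j)\,xy^{j+1}\ .
\label{qes}
\ee
Up to a sign it is the raising operator of the quasi-exactly solvable
realization of $sl(2)$ \cite{turb}. The coordinate $x$ generates an
invariant space of dimension $N+1$. Hence no bound exists if only one
coordinate is assumed to lie in a finite dimensional invariant space.
\item In characteristic $p$ the field $x^2\partial_x$ is locally nilpotent
and $\dim V=p$. The assumption on $k$ is thus needed.
\end{itemize}
The difficulty is to exclude that a mechanism like (\ref{qes}), triggered by
special values of the coefficients, truncates all the coordinates at once.

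\section{The size of the invariant space}

\head{Proposition 1}
\noindent{\it There are computable functions $B(n,d)$ and $E(n,d)$ with the
following property. If the family (\ref{fields}) is locally finite, then
\be
\dim V\leq B(n,d)\ .
\ee
If moreover $X$ is the affine space, all the elements of $V$ have degree at
most $E(n,d)$.}

\head{Proposition 2}
\noindent{\it There is a computable function $B'(n,d)$ with the following
property. Let $\sigma$ be a $k$-automorphism of the algebra (\ref{alg}) such
that the $\sigma x_j$ are given by polynomials of degree at most $d$. If
$\sigma$ is unipotent, that is if $\sigma-1$ is locally nilpotent, then
$(\sigma-1)^{B'(n,d)}x_j=0$ for all $j$.}
\vspace{0.4cm}

The bounds do not depend on $k$, on $r$ and $s$, or on the values of the
coefficients. We first draw the consequences, writing $B=B(n,d)$.

\begin{description}
\item[Recognition.]
The spaces $V_l$ increase strictly until they reach $V$. Consequently
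\begin{eqnarray}
D_1,\ldots,D_r\ \mbox{is locally finite}&\Longleftrightarrow&
\dim V_{B+1}\leq B\ ,\label{testlf}\\
D\ \mbox{is locally nilpotent}&\Longleftrightarrow&
D^Bx_1=\cdots=D^Bx_n=0\ .\label{testln}
\end{eqnarray}
Over any computable field of characteristic zero the right hand sides are
decided by linear algebra in $k[X]$. Proposition 2 gives the corresponding
test for unipotent automorphisms.

\item[Polynomial flows.]
A polynomial vector field on $\mathbb R^n$ or $\C^n$ has a polynomial flow
exactly when it is locally finite \cite{bm,cz}. This is therefore decided by
(\ref{testlf}), and the flow has degree at most $E(n,d)$ at all times. More
generally, let $G$ be a connected algebraic group of automorphisms of $\C^n$
whose Lie algebra is generated by fields of degree at most $d$. Then $G$
preserves $V$. Hence its elements have degree at most $E(n,d)$, and
$\dim G\leq B^2$.

\item[Closedness.]
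Fix $X$ and a finite dimensional space of derivations of $k[X]$. One value
of $d$ serves for the whole space, and the conditions (\ref{testlf}) and
(\ref{testln}) are polynomial equations. The locally finite derivations, the
locally nilpotent derivations and the locally finite $r$-tuples thus form
Zariski closed sets. In the same way the unipotent elements are closed in
the ind-group ${\rm Aut}(X)$.
\end{description}

\section{Exponents of formal trajectories}

We use the fields
\be
K=\C((z))\ \subset\ L=\C((t))((z))
\ee
and the $K$-linear derivation $\theta=t\,\partial/\partial t$ of $L$. The
{\it leading monomial} $z^pt^q$ of a non zero $u\in L$ is obtained by taking
first the lowest power of $z$ and then the lowest power of $t$ in its
coefficient. We call $q$ the {\it exponent} of $u$. Leading monomials define
a valuation, whose ring and maximal ideal are
\be
\cO=\C+\cM\ ,\qquad \cM=t\,\C[[t]]+z\,\C((t))[[z]]\ .
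\ee
Since $\theta$ multiplies $z^pt^q$ by $q$, we have $\theta\cO\subset\cM$
and, for $u$ of exponent $q$,
\be
\theta^ju/u\ \in\ q^j+\cM\qquad(j\geq1)\ .
\label{euler}
\ee

Let $A$ be a $\Q$-algebra and $\phi:A\to F$ a homomorphism into a field. A
{\it $\phi$-derivation} is a $\Q$-linear map $\psi:A\to F$ such that
$\psi(hh')=\phi(h)\psi(h')+\phi(h')\psi(h)$. Suppose that
\be
A=\Q[y_1,\ldots,y_m]/(\rho_1,\ldots,\rho_c)\ .
\label{pres}
\ee
By means of the values $\psi(y_i)$, the $\phi$-derivations are then
identified with the vectors of $F^m$ annihilated by the gradients
$\nabla\rho_l$ at the point $\phi(y)$.

\head{Proposition 3}
\noindent{\it Let $A$ be given by (\ref{pres}), let $\Theta$ be a derivation
of $A$ and let $f$ be a unit of $A$. One can compute a finite set
$\Sigma\subset\C$ with the following property. Let $\phi:A\to L$ be a
homomorphism such that
\begin{enumerate}
\item $\phi\,\Theta=\theta\,\phi$,
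\item the $\phi$-derivations are spanned over $L$ by those which satisfy
$\psi\,\Theta=\theta\,\psi$.
\end{enumerate}
Then the exponent of $\phi(f)$ belongs to $\Sigma$.}
\vspace{0.4cm}

To compute $\Sigma$ means to compute a non zero polynomial with rational
coefficients having $\Sigma$ as its set of roots. The first condition says
that $\phi$ is a trajectory of $\Theta$. The second says that the equations
linearized along $\phi$ have a complete system of solutions in $L$. It
cannot be dropped. For $A=\Q[a,f,f^{-1}]$, $\Theta a=0$ and $\Theta f=af$,
every integer $N$ occurs as the exponent of the trajectory $a=N$, $f=t^N$.
Here the variation with respect to $a$ is $t^N\log t$, which is not in $L$.

We need two lemmas. The first is a logarithmic variant of the finiteness of
the set of asymptotic critical values \cite{kos,jk}. We give a direct proof.

\head{Lemma 1}
\noindent{\it Let $A$ be given by (\ref{pres}) and let
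$g,h_1,\ldots,h_p\in A$. One can compute a finite set $\Sigma\subset\C$ with
the following property. Let $F$ be a field with a valuation ring of the form
$\C+\cM$, where $\cM$ is the maximal ideal. Let $\phi:A\to F$ be a
homomorphism and let $\beta_1,\ldots,\beta_p\in F$ be such that
\be
\psi(g)=\sum_j\beta_j\,\psi(h_j)
\label{crit}
\ee
for every $\phi$-derivation $\psi$. If $\beta_j\phi(h_j)\in\cM$ for all $j$
and $\phi(g)\in\lambda+\cM$ with $\lambda\in\C$, then $\lambda\in\Sigma$.}
\vspace{0.3cm}

\noindent{\it Proof.}
Represent $g$ and the $h_j$ by polynomials in $y$. Let $W$ be the affine
scheme over $\Q$, with coordinates $(y,\beta,\gamma)$, defined by
\be
\rho_l(y)=0\ ,\qquad
\nabla g=\sum_j\beta_j\nabla h_j+\sum_l\gamma_l\nabla\rho_l\ .
\label{W}
\ee
Consider on $W$ the map $\pi=(g,\beta_1h_1,\ldots,\beta_ph_p)$. The ideal
$J$ of the polynomials $P\in\Q[T,S_1,\ldots,S_p]$ with $P\circ\pi=0$ is
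computable by elimination. Let $\Sigma$ be the set of the common roots of
the polynomials $P(T,0,\ldots,0)$, $P\in J$.

By linear algebra, (\ref{crit}) provides $\gamma_l\in F$ such that
$(\phi(y),\beta,\gamma)$ is an $F$-point of $W$. We evaluate $P\circ\pi=0$
at this point and reduce modulo $\cM$. This gives $\lambda\in\Sigma$.

It remains to see that $\Sigma$ is finite. Otherwise $\Sigma=\C$, and we can
choose $\lambda\in\Sigma$ transcendental over $\Q$. The point
$(\lambda,0,\ldots,0)$ lies in the closure of $\pi(W(\C))$. It is therefore
the limit of $\pi$ along a branch of a curve of $W$. In other words, $W$ has
a point with coordinates in a field of Laurent series $\C((\tau))$ at which
\be
g=\lambda+O(\tau)\ ,\qquad \beta_jh_j=O(\tau)\ .
\ee
Choose a derivation $\delta$ of the field $\C$ with $\delta\lambda=1$ and
let it act on $\C((\tau))$ coefficient by coefficient. The polynomials
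$g,h_j,\rho_l$ have rational coefficients. The scalar product of (\ref{W})
with the vector $\delta y$ therefore reads
\be
\delta g=\sum_j\beta_j\,\delta h_j\ .
\ee
The left hand side is $1+O(\tau)$. The right hand side is $O(\tau)$, because
$\delta$ does not lower the order of a series. This is a contradiction.
\hfill$\Box$

\head{Lemma 2}
\noindent{\it Let $U\subset L$ be a $K$-vector space of dimension at most
$m$. There are $b_0\in\cM$ and $b_2,\ldots,b_{m+1}\in\cO$ such that
\be
\theta u=b_0\,u+\sum_{j=2}^{m+1}b_j\,\theta^ju\qquad\mbox{for all }u\in U\ .
\label{ode}
\ee}

\noindent{\it Proof.}
Let $l=\dim U$, which we may assume positive. We first show that $U$ has a
basis $u_1,\ldots,u_l$ with distinct exponents $q_1,\ldots,q_l$. The order
in $z$ defines a norm on $U$, and all norms on a finite dimensional space
over the complete field $K$ are equivalent. Hence
$U_0=U\cap\C((t))[[z]]$ is a free $\C[[z]]$-module of rank $l$. Setting
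$z=0$ embeds $U_0/zU_0$ into $\C((t))$. By Gaussian elimination its image
has a basis of series with distinct orders in $t$. We lift this basis to
$U_0$.

It is enough to satisfy (\ref{ode}) for the $u_i$. Put
$s_{ij}=\theta^ju_i/u_i$, so that $s_{ij}\in q_i^j+\cM$ by (\ref{euler}).
\begin{itemize}
\item If no $q_i$ vanishes, we solve the $l$ equations
$s_{i1}=\sum_{j=2}^{l+1}b_js_{ij}$. Modulo $\cM$ the matrix is a Vandermonde
matrix with rows multiplied by $q_i^2$. It is thus invertible over $\cO$.
\item If one exponent vanishes, say $q_1=0$, we solve
$s_{i1}=b_0+\sum_{j=2}^{l}b_js_{ij}$. Modulo $\cM$ the first row of the
matrix is $(1,0,\ldots,0)$ and the complementary minor is of the previous
type. The solution again lies in $\cO$, and the first equation gives
$b_0\in\cM$.
\end{itemize}
The remaining coefficients are taken to be zero. \hfill$\Box$
\vspace{0.4cm}

\noindent{\it Proof of proposition 3.}
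Define elements of $A$ by
\be
g_1=\Theta f/f\ ,\qquad g_{j+1}=\Theta g_j\ .
\ee
Let $\Sigma$ be the set given by Lemma 1 for $g=g_1$, with the functions
$f,g_2,\ldots,g_{m+1}$ as the $h_j$. Let $\phi$ satisfy the two conditions
and let $q$ be the exponent of $\phi(f)$. From (\ref{euler}) and
$\theta\cO\subset\cM$ we get
\be
\phi(g_1)\in q+\cM\ ,\qquad \phi(g_j)\in\cM\quad(j\geq2)\ .
\label{small}
\ee
Choose a basis of the $\phi$-derivations made of elements with
$\psi\Theta=\theta\psi$. It has at most $m$ elements. For each of them put
$u_\psi=\psi(f)/\phi(f)$. Then
\be
\psi(g_1)=\frac{\theta\psi(f)}{\phi(f)}
-\frac{\psi(f)\,\theta\phi(f)}{\phi(f)^2}=\theta u_\psi\ ,
\qquad \psi(g_j)=\theta^ju_\psi\ .
\ee
Lemma 2, applied to the $K$-span of the $u_\psi$, yields
\be
\psi(g_1)=\frac{b_0}{\phi(f)}\,\psi(f)+\sum_{j=2}^{m+1}b_j\,\psi(g_j)
\ee
for the elements of the basis, hence for all $\phi$-derivations. Since
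$b_0\in\cM$ and, by (\ref{small}), $b_j\phi(g_j)\in\cM$, Lemma 1 gives
$q\in\Sigma$. \hfill$\Box$

\section{Proof of proposition 1}

The proof compares the growth at infinity of all the functions $D_wx_j$ with
that of finitely many of them. We proceed in several steps.

\begin{description}
\item[The universal family.]
Only the linear spans of the $e_l$ and of the vectors
$(p_{i1},\ldots,p_{in})$ matter. Removing redundant elements or adding
zeros, we may assume $s=\binom{n+d}{n}$ and $r=ns$. The $D_i$ preserve the
ideal of $X$, so that
\be
\sum_jp_{ij}\,\frac{\partial e_l}{\partial x_j}=\sum_{l'}c_{ill'}\,e_{l'}\ .
\label{cof}
\ee
By the effective ideal membership theorem of Hermann \cite{hermann}, the
polynomials $c_{ill'}$ can be chosen with degrees bounded by a computable
function of $n$ and $d$.

The coefficients of the $e_l$, $p_{ij}$ and $c_{ill'}$ generate a subfield
of $k$ which can be embedded into $\C$. In characteristic zero, neither the
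reducedness of (\ref{alg}) nor the dimensions and degrees in question are
affected by a field extension. We may thus take $k=\C$.

Now regard all these coefficients as indeterminates. Let $S$ be the
$\Q$-algebra which they generate, subject to the relations expressing
(\ref{cof}), and let
\be
R=S[x_1,\ldots,x_n]/(e_1,\ldots,e_s)\ .
\ee
Formula (\ref{fields}) defines derivations of $R$ which vanish on $S$. We
still call them $D_i$. These objects depend only on $n$ and $d$. A
particular family is obtained from a homomorphism $S\to\C$, with
$\C[X]=R\otimes_S\C$.

For $f$ equal to one of the coordinates $x_j$ we put
\be
A=R\Bigl[\,t\,,\,\frac1{f\,(t-1)\cdots(t-r)}\Bigr]\ ,\qquad
\Theta=t\Bigl(\frac{\partial}{\partial t}+\sum_{i=1}^r\frac{D_i}{t-i}\Bigr)\ .
\label{univ}
\ee
Proposition 3 gives a finite set for each of the $n$ choices of $f$. Let
$\nu=\nu(n,d)$ be the largest positive integer in these sets, or zero if
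there is none. It is a computable function of $n$ and $d$.

From now on we fix a locally finite family, a coordinate $f$ and an {\it
arc} of $X$, that is a $\C$-algebra homomorphism $\xi:\C[X]\to K$. We also
write $\xi$ for the composite $R\to K$. We are going to prove that
\be
\min_w\ \ord_z\,\xi(D_wf)\ =\ \min_{|w|\leq\nu}\ \ord_z\,\xi(D_wf)\ .
\label{key}
\ee

\item[The trajectory.]
Define the iterated integrals $I_w\in\Q[[t]]$ by
\be
I_\emptyset=1\ ,\qquad
I_{wi}(t)=\int_0^t\frac{I_w(t')}{t'-i}\,dt'\ .
\ee
The series $I_w$ is divisible by $t^{|w|}$. These series are the
hyperlogarithms with poles $1,\ldots,r$. It is a classical fact that they
are linearly independent over $\C$, see \cite{chen,ddms}. For a $\Q$-linear
map $\eta$ from $R$ into a commutative $\Q$-algebra we put
\be
\hat\eta(h)=\sum_wI_w(t)\,\eta(D_wh)\ .
\label{hat}
\ee
This formal power series in $t$ satisfies
\be
\frac{\partial}{\partial t}\,\hat\eta(h)=
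\sum_i\frac{\hat\eta(D_ih)}{t-i}\ ,\qquad \hat\eta(h)|_{t=0}=\eta(h)\ .
\label{flow}
\ee
If $\eta$ is a homomorphism, so is $\hat\eta$. Indeed the defect
$C(h,h')=\hat\eta(hh')-\hat\eta(h)\hat\eta(h')$ vanishes at $t=0$, and its
derivative is $\sum_i[C(D_ih,h')+C(h,D_ih')]/(t-i)$. By induction it is
divisible by every power of $t$.

In particular $\phi=\hat\xi$ is a homomorphism. Let $\eta:R\to K$ be a
$\xi$-derivation. The same remark, applied to the homomorphism
$\xi+\varepsilon\eta$ with $\varepsilon^2=0$, shows that $\hat\eta$
satisfies the Leibniz rule with respect to $\phi$.

\item[The poles are bounded.]
So far the series $\phi(h)$ and $\hat\eta(h)$ lie in $K[[t]]$. We claim that
they lie in the subring
\be
\Lambda=\C[[t,z]][z^{-1}]\ ,
\ee
which is contained in $L$. This is where local finiteness of the whole
algebra is used. It suffices to show that, for fixed $h$, the elements
$\xi(D_wh)$ and $\eta(D_wh)$ span finite dimensional spaces over $\C$. For
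$\xi$ this is the hypothesis.

For $\eta$ some care is needed, since $\eta$ need not vanish on $S$: it may
vary the coefficients of the fields and of the equations. Consider the
$\C[X]$-module of differentials
\be
M=\Omega_{R/\Q}\otimes_R\C[X]\ .
\ee
The Lie derivatives
${\cal L}_i(dh\otimes b)=d(D_ih)\otimes b+dh\otimes D_ib$ are $\C$-linear
operators on $M$. Let $M'$ be the submodule generated by the $da\otimes1$,
where $a$ runs over the generators of $S$. Since $D_ia=0$, it is an
equivariant quotient of a finite sum of copies of $\C[X]$. The module
$M/M'=\Omega_{\C[X]/\C}$ is an equivariant quotient of
$\C[X]\otimes_\C\C[X]$. The family of the ${\cal L}_i$ is therefore locally
finite on $M'$ and on $M/M'$.

It is then locally finite on $M$. Indeed any element lies in a finite
dimensional space $Z$ with ${\cal L}_iZ\subset Z+M'$ for all $i$. There is a
finite dimensional invariant space $Z'\subset M'$ with
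${\cal L}_iZ\subset Z+Z'$, and $Z+Z'$ is invariant. Finally $\eta(D_wh)$ is
the image of ${\cal L}_w(dh\otimes1)$ under the $\C$-linear map
$dh\otimes b\mapsto\eta(h)\xi(b)$. The claim follows.

\item[The linearized equations.]
Assume that $\phi(f)\neq0$. We extend $\phi$ to a homomorphism $A\to L$ by
$\phi(t)=t$, and each $\hat\eta$ to a $\phi$-derivation of $A$ by
$\hat\eta(t)=0$. The difference $\theta\phi-\phi\Theta$ is a
$\phi$-derivation. It vanishes on $R$ by (\ref{flow}), and on $t$, so it is
zero. The same argument then gives $\theta\hat\eta=\hat\eta\Theta$.

Let $\eta_1,\ldots,\eta_p$ be a basis over $K$ of the $\xi$-derivations of
$R$. A matrix with entries in $\Lambda$ has rank at least equal to the rank
of its value at $t=0$. Applied to the values of the $\hat\eta_i$ on the
generators of $R$, this shows that the $\hat\eta_i$ are independent over
$L$. Applied to the Jacobian matrix of the relations of $R$, it shows that
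the $\phi$-derivations of $R$ form a space of dimension at most $p$. The
$\hat\eta_i$ are thus a basis of this space.

On $A$ there is one more dimension, corresponding to $t$. It is supplied by
$\psi_0=\theta\phi$, which satisfies $\psi_0(t)=t\neq0$ and
$\psi_0\Theta=\theta\psi_0$. Both conditions of proposition 3 hold. Hence
{\it the exponent of $\phi(f)$ is at most $\nu$}.

\item[Proof of (\ref{key}).]
If all the $\xi(D_wf)$ vanish there is nothing to prove. Otherwise the left
hand side of (\ref{key}) is an integer $\mu$. Let $\kappa_w\in\C$ be the
coefficient of $z^\mu$ in $\xi(D_wf)$.

For $\alpha\in\C$ the family $\alpha D_1,\ldots,\alpha D_r$ is also locally
finite, and it comes from the same universal family. The preceding steps
apply to it. The corresponding series $\phi(f)$ contains no power of $z$
lower than $z^\mu$, and the coefficient of $z^\mu$ is
\be
\sum_w\alpha^{|w|}\,\kappa_w\,I_w(t)\ \in\ \C[\alpha][[t]]\ .
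\label{lead}
\ee
The $\kappa_w$ are not all zero and the $I_w$ are independent. Hence
(\ref{lead}) is not identically zero, and we can fix a value of $\alpha$ for
which it is a non zero series in $t$. Its order in $t$ is the exponent of
$\phi(f)$, so it is at most $\nu$. Since $t^{|w|}$ divides $I_w$, some
$\kappa_w$ with $|w|\leq\nu$ is non zero. This proves (\ref{key}).

\item[From arcs to dimensions.]
For $|w|\leq\nu$ the function $D_wx_j$ is given by a polynomial of degree at
most
\be
E=E(n,d)=1+\nu\,(d-1)\ .
\ee
By (\ref{key}), for every $u\in V$ and every arc $\xi$,
\be
\ord_z\,\xi(u)\ \geq\
E\,\min\{0,\ord_z\xi(x_1),\ldots,\ord_z\xi(x_n)\}\ .
\label{growth}
\ee
In the affine space we take $\xi(x_j)=c_j/z$ with general $c_j\in\C$ and
obtain $\deg u\leq E$.

In general, let $Y$ be an irreducible component of $X$, of dimension $p$ and
degree $\Delta$. Choose a linear projection $Y\to\C^p$ whose center does not
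meet the projective closure of $Y$. It is finite of degree $\Delta$. On an
arc of $Y$ the minimum in (\ref{growth}) is unchanged if the $x_j$ are
replaced by the coordinates of $\C^p$.

Let $u\in V$ be non zero on $Y$. Its norm is a non zero polynomial on
$\C^p$. The point $c/z$, for general $c\in\C^p$, has $\Delta$ preimages.
They become arcs when $z$ is replaced by a suitable power of $z$. By
(\ref{growth}) the norm has degree at most $E\Delta$. Fix a point of $Y$ in
an unramified fibre of the projection. Near this point $u$ divides its norm,
so it vanishes there to order at most $E\Delta$. The restriction of $V$ to
$Y$ has therefore dimension at most $\binom{E\Delta+p}{p}$. This is also
true for $p=0$.

By the B\'ezout inequality \cite{heintz}, the sum of the degrees of the
components of $X$ is at most $d^n$. As $X$ is reduced, a function is
determined by its restrictions to the components. We can thus take
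\be
B(n,d)=d^n\binom{Ed^n+n}{n}\ .
\ee
\end{description}
The proof of proposition 1 is complete.

The construction also gives an order of magnitude. For the affine space the
$e_l$ and the $c_{ill'}$ can be omitted, and $S$ is a polynomial ring. The
algebra (\ref{univ}) has $m=O(n^2\binom{n+d}{n}^2)$ generators. The
equations (\ref{W}) and the map $\pi$ involve $O(m)$ variables. Their
degrees, and the bit sizes of their integer coefficients, are $m^{O(1)}$.
The Zariski closure of $\pi(W(\C))$ is its closure in the usual topology.
Hence the finite set $\Sigma\cap\mathbb R$ is defined by a real formula with
one universal quantifier followed by $O(m)$ existential ones. Quantifier
elimination \cite[Theorem 14.16]{bpr} describes it by polynomials whose
coefficients have bit size $m^{O(m)}$. The elementary bound on the roots of
an integer polynomial then gives
\be
\log E(n,d)\leq m^{O(m)}
\label{size}
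\ee
for the affine space.

\section{Proof of proposition 2}

We follow the same steps with a discrete time. As before we take $k=\C$ and
form a universal ring $R$ over a ring of coefficients $S$. The relations
(\ref{cof}) are replaced by $e_l(p_1,\ldots,p_n)=\sum c_{ll'}e_{l'}$, where
$p_j$ represents $\sigma x_j$. The ring $R$ carries an endomorphism $\sigma$
which fixes $S$. We extend it to $R[t]$ by $\sigma t=t+1$.

Let $m$ be the number of generators of $R$ and let $f$ be a coordinate. In
the localization $A$ of $R[t]$ at $f,\sigma f,\ldots,\sigma^mf$ we define
\be
g_1=t\,\frac{\sigma f-f}{f}\ ,\qquad
g_{j+1}=t\,(\sigma g_j-g_j)\quad(1\leq j\leq m)\ .
\ee
Let $\Sigma$ be given by Lemma 1 for $g=g_1$ and the functions
$t,f,g_2,\ldots,g_{m+1}$.

Consider a unipotent automorphism of $\C[X]$. Suppose that $f\neq0$ in
$\C[X]$ and let $N$ be the largest integer with $(\sigma-1)^Nf\neq0$. It is
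enough to prove that $N\in\Sigma$.

Since $X$ is reduced, there is a point $\xi:\C[X]\to\C$ where
$(\sigma-1)^Nf$ does not vanish. The operator
$dh\otimes b\mapsto d(\sigma h)\otimes\sigma b$ is locally unipotent on the
modules $M'$ and $M/M'$ defined as in Sect.~5, hence on $M$. Therefore, for
$h\in R$ and for a $\xi$-derivation $\eta:R\to\C$, there are polynomials
$\phi(h),\hat\eta(h)\in\C[t]$ with
\be
\phi(h)(l)=\xi(\sigma^lh)\ ,\qquad \hat\eta(h)(l)=\eta(\sigma^lh)\ ,\qquad
l=0,1,2,\ldots
\ee
The polynomial $F=\phi(f)$ has degree $N$. Evaluation at the integers shows
that $\phi$ is a homomorphism, that $\hat\eta$ is a $\phi$-derivation, and
that both transform $\sigma$ into the shift $t\mapsto t+1$. By the rank
argument of Sect.~5, the $\hat\eta$ span the $\phi$-derivations of $R$ over
$\C(t)$. We extend these maps to $A$ by $\phi(t)=t$ and $\hat\eta(t)=0$.

Let now $\cO$ and $\cM$ consist of the rational functions which are bounded,
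respectively which vanish, at $t=\infty$. Put
\be
\vartheta u=t\,[u(t+1)-u(t)]\ ,\qquad
T_ju=\vartheta^{\,j-1}\Bigl(\frac{F(t+1)}{F(t)}\,\vartheta u\Bigr)\ .
\ee
We have $\vartheta\cO\subset\cM$, and $T_ju/u\in q^j+\cM$ for a rational
function $u$ of degree $q$. With $u_\eta=\hat\eta(f)/F$, the quotient rule
gives
\be
\phi(g_1)\in N+\cM\ ,\qquad \phi(g_j)\in\cM\ \ (j\geq2)\ ,\qquad
\hat\eta(g_j)=T_ju_\eta\ .
\ee
The $u_\eta$ form a $\C$-vector space of dimension at most $m$, which has a
basis of elements with distinct degrees. The Vandermonde argument of Lemma 2
applies with $T_j$ in place of $\theta^j$. It provides $b_0\in\cM$ and
$b_j\in\cO$ such that
\be
\psi(g_1)=b_0\,\frac{\psi(f)}{F}+\sum_{j=2}^{m+1}b_j\,\psi(g_j)
+b\,\frac{\psi(t)}{t}
\label{disc}
\ee
for all $\psi=\hat\eta$, whatever the value of $b$. We fix $b$ by requiring
(\ref{disc}) for $\psi_0=t\frac{d}{dt}\circ\phi$ as well. The relation then
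holds for all the $\phi$-derivations of $A$. The operator $t\frac{d}{dt}$
maps $\cO$ into $\cM$, and $tF'/F\in\cO$, so that $b\in\cM$. Lemma 1 gives
$N\in\Sigma$, which proves the proposition.

\section{Summary and Conclusions}

A locally finite family of polynomial vector fields preserves a space which
contains the coordinates and whose dimension is bounded in terms of the
number of variables and of the degree. The bound is computable, and it is
valid on all affine varieties in characteristic zero. Local finiteness and
local nilpotency are thereby reduced to finitely many polynomial equations
in the coefficients. The same is true for the unipotency of an automorphism.

The reason is that local finiteness is inherited by the variations with
respect to the coefficients. These variations contain no logarithms, and the
exponents of the trajectories are then confined to a finite set. In the
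quasi-exactly solvable example (\ref{qes}) the variation with respect to $N$
is not locally finite, and the dimension of the invariant space is indeed
arbitrary.

Two questions are left open. The estimate (\ref{size}) is very far from the
degree $d^{n-1}$ of the triangular flows, and we do not know the true order
of growth. Also, proposition 2 concerns unipotent automorphisms only. Our
argument does not bound the degrees of the iterates of a general locally
finite automorphism, for instance one of finite order.

\end{document}
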